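\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mean}[1]{\langle #1\rangle}

\title{K-stability of weighted complete intersections of small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In 2001 Johnson and Koll\'ar classified the quasi-smooth Fano weighted hypersurfaces of index one in dimensions two and three, and found K\"ahler--Einstein metrics on many of them (\cite{JK1}, \cite{JK2}). Whether index one always forces K-stability has been studied ever since. See \cite{CPS} for surfaces, \cite{KOW} and \cite{ST} for threefold hypersurfaces, and \cite{Ok} and \cite{WCI} for threefold complete intersections. In arbitrary dimension there are results for hypersurfaces with restricted weights (\cite{ST}, \cite{CFST}). In ordinary projective space, Zhuang treated smooth complete intersections of index one whose dimension is at least ten times their codimension \cite{Zh}. Campo, DeVleming and Duarte Guerreiro treated the general member of each multidegree, as well as certain smooth weighted families \cite{CDG}.

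One would like a criterion that applies to every quasi-smooth member of a family, in any dimension and codimension, and that requires no case-by-case study of the orbifold points. One would also like the index to be allowed to grow with the dimension. For smooth hypersurfaces, Abban and Zhuang allow it to grow like the cube root of the dimension \cite{AZ2}; see \cite{LX} for further cases.

In this paper I give such a criterion. It shows in particular that \emph{every quasi-smooth Fano weighted complete intersection of index one whose equations have no quadratic terms is K-stable}, and it allows the index to grow linearly with the dimension. Many equations with quadratic terms are covered too, but not all. The index one problem therefore remains open for the varieties described in Section \ref{remains}.

\section*{Introduction}

We work over $\C$. Let $R=\C[x_0,\ldots,x_N]$, where $x_i$ has degree $a_i$ and $0<a_0\leq\cdots\leq a_N$. Let $X\subset\Pro(a_0,\ldots,a_N)$ be a quasi-smooth Fano complete intersection of codimension $s\geq1$ and dimension $n=N-s\geq 1$. This means:
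\begin{itemize}
\item $X$ is defined by homogeneous polynomials $f_1,\ldots,f_s$ of degrees $d_1\leq\cdots\leq d_s$, with no linear terms;
\item the matrix $(\partial f_j/\partial x_i)$ has rank $s$ at every nonzero point of the affine cone over $X$;
\item the \emph{index} $I=\sum a_i-\sum d_j$ is positive.
\end{itemize}
We do not assume that $X$ is well formed. K-stability of $X$ will mean K-stability of the log Fano pair $(X,\Delta)$, where $\Delta$ is the orbifold divisor; if $X$ is well formed, then $\Delta=0$.

The main result, Theorem \ref{main}, says that $X$ is K-stable under the following two hypotheses:
\begin{itemize}
\item[(A)] $2sI\leq (n+1)a_0$.
\item[(B)] At every point of $X$, some coordinate $x_i$ with $2a_i<d_1$ is nonzero.
\end{itemize}
If the equations have no quadratic terms, then (B) always holds, and (A) holds whenever $I\leq a_0$. For comparison, the Lichnerowicz obstruction of \cite{GMSY} says that $I\leq(n+1)a_0$ is necessary for a K\"ahler--Einstein metric.

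Suppose that $X$ is not K-stable. By the theorem of Liu, Xu and Zhuang, it has an optimal degeneration $X_0$, defined by a filtration of its coordinate ring. We lift this filtration to $R$, giving the equations $f_j$ a common weight $t$, and we make $t$ as small as possible. The associated graded ring $B$ is the total space of a deformation of the cone over $X_0$, with parameters $f_1,\ldots,f_s$.

The partial derivatives $\partial/\partial x_i$ induce commuting derivations of $B$. Because they lower degrees, they give upper bounds for average degrees along their orbits. We use these bounds twice. First, if the orbits have dimension greater than $s$, we find a valuation which contradicts the optimality of $X_0$. So the orbits have dimension $s$, and differentiation with respect to $f_j$ along them defines a rational vector field. Second, if one of these vector fields has a pole, a component of the polar divisor gives another such valuation. So the vector fields are regular. But then they trivialize the deformation, and $t$ could have been made smaller.

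Several ingredients are borrowed. Passing to leading terms of locally nilpotent derivations is Makar-Limanov's method \cite{ML}. Lemma \ref{multiply} is the algebraic form of the Lichnerowicz obstruction (cf.\ \cite{RT}), and Lemma \ref{differentiate} is its counterpart for derivations. The use of bases compatible with two filtrations, one of them defined by equations, comes from Abban and Zhuang \cite{AZ1}. The new steps are the minimal lift of Section \ref{lifting} and the two valuations of Section \ref{tests}.

Section \ref{setup} puts the numerical criterion in a form suited to cones, and Section \ref{review} reviews optimal degenerations. Section \ref{example} gives an example which explains the shape of (A). The ring $B$ is constructed in Section \ref{lifting}. Section \ref{estimates} contains four estimates, which are applied in Section \ref{tests}. The theorem and its corollaries are in Section \ref{together}, and the last section discusses what is left open. Schematically:
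\[
\begin{array}{c}
\mbox{an optimal degeneration of $X$}\\
\Downarrow\\
\mbox{a lift to $R$ of minimal weight $t$, and derivations of $B$}\\
\Downarrow\\
\mbox{regular vector fields $\partial/\partial f_1,\ldots,\partial/\partial f_s$ on $\Spec B$}\\
\Downarrow\\
\mbox{a lift of smaller weight, which is absurd.}
\end{array}
\]

\section{The setup}\label{setup}

Put $\Gamma=R/(f_1,\ldots,f_s)$ and $m=n+1$. Then $\Gamma$ is a normal Gorenstein domain of dimension $m$, its canonical module is generated in degree $I$, and $-(K_X+\Delta)\sim_{\mathbb Q}\mathcal O_X(I)$. Hypotheses (A) and (B) are unchanged by rescaling all degrees, so we assume that $\gcd(a_0,\ldots,a_N)=1$.

\subsection{Mean weights}
Let $M=\bigoplus_{k\geq0}M_k$ be a graded vector space with finite-dimensional pieces. A \emph{weight function} is a real function $w$ on the nonzero homogeneous elements such that each set $\{g\in M_k: w(g)\geq\lambda\}\cup\{0\}$ is a subspace. A basis of $M_k$ is \emph{compatible} with $w$ if each of these subspaces is spanned by basis vectors. Let $W_k(w)$ be the sum of the weights of a compatible basis. For $0<z<1$ put
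\[
\mean{w}_z=(1-z)\,\frac{\sum_k W_k(w)z^k}{\sum_k(\dim M_k)z^k},
\qquad \mean{w}=\lim_{z\to1}\mean{w}_z,
\]
when the limit exists. In this paper $\dim M_k$ grows polynomially and all weights are $O(k)$, so the series converge.

Every basis of $M_k$ has total weight at most $W_k(w)$. Also, any two filtrations of a finite-dimensional vector space have a common compatible basis. Hence for three weight functions,
\begin{equation}\label{superadd}
w\geq w_1+w_2\quad\Longrightarrow\quad \mean{w}_z\geq\mean{w_1}_z+\mean{w_2}_z .
\end{equation}

\subsection{The numerical criterion on the cone}
By a divisorial valuation of a function field we mean $\mu=c\cdot\ord_E$, where $E$ is a prime divisor on a normal model and $c>0$ is rational. For a nonzero rational top form $\omega$, set
\[
A_\omega(\mu)=c\,(\ord_E\omega+1).
\]
For the trivial valuation set $A_\omega=0$. If $\omega$ generates the canonical sheaf of a variety on which $\mu$ has a center, this is the log discrepancy. We shall also use valuations which have no center.

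Recall that
\[
\delta(X,\Delta)=\inf_E\frac{A_{X,\Delta}(E)}{S_{X,\Delta}(E)},
\]
where $S_{X,\Delta}(E)$ is the expected vanishing order of $-(K_X+\Delta)$ along the divisor $E$ over $X$. The pair is K-semistable if and only if $\delta\geq1$, and K-stable if and only if $\delta>1$ (\cite{BJ}, \cite{LXZ}).

Let $\mu$ be a divisorial valuation of $\Frac\Gamma$ which is invariant under the $\mathbb G_m$-action, and let $\bar\mu$ be its restriction to $\C(X)$. For homogeneous $g$, the number $\mu(g)$ is the order of the section $g$ along $\bar\mu$ plus $\sigma(\mu)\deg g$, where
\[
\sigma(\mu)=\min_{\deg g>0}\mu(g)/\deg g .
\]
If $\omega$ is a homogeneous generator of the canonical module, then
\begin{equation}\label{dictionary}
A_\omega(\mu)=A_{X,\Delta}(\bar\mu)+I\sigma(\mu),\qquad
\mean{\mu}=\frac mI\bigl(S_{X,\Delta}(\bar\mu)+I\sigma(\mu)\bigr).
\end{equation}
The first identity is the usual formula for log discrepancies on an orbifold cone (cf.\ \cite{Ko}, Sections 3.1 and 9.3). For the second, $W_k(\mu)/(k\dim\Gamma_k)$ tends to $S_{X,\Delta}(\bar\mu)/I+\sigma(\mu)$ along sufficiently divisible $k$, by \cite{BJ}. The limit along all $k$ is the same, since multiplication by a fixed element shifts $\mu$ by a constant and has a cokernel of dimension $O(k^{m-2})$. Finally, the Hilbert series of $\Gamma$ has a pole of order $m$ at $z=1$.

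The same formulas hold for any normal Gorenstein cone over a log Fano pair.

\section{A review of optimal degenerations}\label{review}

From now until the end of the proof of Theorem \ref{main}, except in Section \ref{example}, we assume that (A) holds and that $\delta:=\delta(X,\Delta)\leq1$. Put $\gamma=\delta I/m$. Then (A) gives
\begin{equation}\label{gammabound}
0<\frac{\gamma}{a_0}\leq\frac1{2s}.
\end{equation}

\subsection{The degenerate cone}
The following is the deep result on which the proof rests.

\begin{theorem}[\cite{LXZ} Theorem 1.2, together with \cite{BLZ}]\label{optimal}
Let $(X,\Delta)$ be a log Fano pair with $\delta(X,\Delta)\leq 1$. Then $\delta(X,\Delta)$ is computed by a prime divisor $F$ over $X$, which induces a nontrivial special test configuration. Its central fiber $(X_0,\Delta_0)$ is a log Fano pair with $\delta(X_0,\Delta_0)=\delta(X,\Delta)$, and this threshold is computed by the valuation of the induced $\mathbb G_m$-action.
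\end{theorem}

For homogeneous $g\in\Gamma$ let $v(g)$ be the order of the section $g$ along $F$, multiplied by a fixed positive integer so that all values are integers. Put $\Gamma_0=\gr_v\Gamma$. This domain has two gradings, which I call \emph{degree} and \emph{weight}.

The extended Rees algebra of $v$ is normal. It is integral over a Veronese subring, which is a section ring of a base change of the test configuration, and the extension of fraction fields is finite. So it is finitely generated, and its spectrum is the orbifold cone over that test configuration. A cone over a plt log Fano pair is plt. By adjunction, $\Spec\Gamma_0$ is a normal klt cone with base $(X_0,\Delta_0)$.

In particular $\Gamma_0$ is a Cohen--Macaulay domain. It has the same Hilbert series as $\Gamma$. By Stanley's theorem (\cite{St}, Theorem 4.4) it is therefore Gorenstein, and its canonical module has a bihomogeneous generator $\omega_0$ of degree $I$. We abbreviate $A_{\omega_0}$ to $A$.

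All weights in $\Gamma_0$ are nonnegative, and some are positive. The weight zero part of $\Gamma_0$ is the homogeneous coordinate ring of the center $Z\subset X$ of $F$. We denote it by $\Gamma_Z$.

\subsection{The inequality we shall contradict}
Let $T$ be the two-dimensional torus defined by the two gradings.

\begin{lemma}\label{test}
Let $\nu$ be a $T$-invariant divisorial valuation of $\Frac\Gamma_0$ which is nonnegative on $\Gamma_Z$. Then
\[
A(\nu)\geq\gamma\mean{\nu}.
\]
The inequality is strict if $\delta<1$ and $\nu$ is positive on all elements of $\Gamma_Z$ of positive degree.
\end{lemma}

{\it Proof.} For a $T$-invariant divisorial valuation $\mu$, put $\beta(\mu)=A(\mu)-\gamma\mean{\mu}$. By (\ref{dictionary}) for $\Gamma_0$ and Theorem \ref{optimal},
\[
\beta(\mu)=A_{X_0,\Delta_0}(\bar\mu)-\delta S_{X_0,\Delta_0}(\bar\mu)+(1-\delta)I\sigma(\mu)\geq(1-\delta)I\sigma(\mu).
\]
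The valuation $\wt$ defined by the weight grading has $\sigma(\wt)=0$ and computes $\delta$, so $\beta(\wt)=0$.

For an integer $c$, let $\nu_c$ be the $T$-invariant valuation which equals $\nu+c\wt$ on bihomogeneous elements. Bihomogeneous bases show that $\mean{\nu_c}=\mean{\nu}+c\mean{\wt}$. Next write $\Frac\Gamma_0=K_0(e_1,e_2)$, where $K_0$ is the field of $T$-invariants and $e_1,e_2$ are bihomogeneous. Then
\[
\omega_0=e_1^{b_1}e_2^{b_2}\,\omega'\wedge d\log e_1\wedge d\log e_2
\]
for a top form $\omega'$ of $K_0$. Every $T$-invariant $\mu$ is monomial in $e_1,e_2$ over $K_0$, so $A(\mu)=A_{\omega'}(\mu|_{K_0})+\mu(e_1^{b_1}e_2^{b_2})$. Hence $A(\nu_c)=A(\nu)+cA(\wt)$, and so $\beta(\nu_c)=\beta(\nu)$.

Take $c$ so large that $\nu_c$ is positive on the finitely many generators of $\Gamma_0$ of positive weight. Then $\sigma(\nu_c)\geq0$, and under the last hypothesis $\sigma(\nu_c)>0$. Apply the first display to $\nu_c$. $\hfill\Box$

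\section{Why the Lichnerowicz bound is not enough}\label{example}

\subsection{An example}
Let $n\geq2$ and $k\geq l\geq 2n$, and consider the hypersurface
\[
f=x^2y+y^k+u^l+w_1^{2n-2}+\cdots+w_{n-1}^{2n-2}.
\]
Rescale the degrees so that $\deg f=1$. Then
\[
a_0=\deg y=\frac1k,\qquad \deg x=\frac{k-1}{2k},\qquad
\frac{I}{ma_0}=\frac{k/l+1/2}{n+1}.
\]
Give $x$ weight $-1$, give $y$ weight $2$, and give the other variables weight $0$. The initial form $f-y^k$ is irreducible, so these weights define a valuation $\mu$ on $\Gamma$. Adjunction gives $A_\omega(\mu)=1$, and the bigraded Hilbert series gives $\mean{\mu}=2/\deg y-1/\deg x$.

By (\ref{dictionary}), K-semistability requires $A_\omega(\mu)\geq (I/m)\mean{\mu}$. So $X$ is K-unstable as soon as
\[
\frac{I}{ma_0}>\frac{k-1}{2k-4}.
\]
Taking $k$ large and $k/l$ slightly greater than $n/2$, we see that for $s=1$ the constant in (A) cannot be improved in any dimension $n\geq2$.

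\subsection{What the example suggests}
Look at the degenerate family $f=x^2y+u^l+\cdots$. The vector field $\partial/\partial y$ sends $f$ to $x^2$. So $x^{-2}\partial/\partial y$ would trivialize the family, were it not for its double pole along $x=0$.

This pole gives rise to the valuation with weights $1$ on $x$ and $-2$ on $y$, which has $A=-1$ and mean weight greater than $-2/a_0$. When $\gamma/a_0\leq1/2$, such a valuation is forbidden by Lemma \ref{test}. We shall find the same structure in an arbitrary optimal degeneration, although we know nothing about its equations.

\section{Lifting the filtration to $R$}\label{lifting}

\subsection{Admissible lifts}
Fix nonzero bihomogeneous generators $G_1,\ldots,G_M$ of $\Gamma_0$, of positive degrees and of weights $v_1,\ldots,v_M$. Fix finitely many bihomogeneous polynomials $P_l$, of weights $w_l$, which generate the ideal of relations among them. Fix a set $\mathcal B\subset\N^M$ such that the monomials $G^\beta$, $\beta\in\mathcal B$, are a basis of $\Gamma_0$.

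A \emph{lift} is a tuple $g=(g_1,\ldots,g_M)$ of homogeneous elements of $R$ whose images in $\Gamma$ have initial forms $G_1,\ldots,G_M$. The images of the $g^\beta$, $\beta\in\mathcal B$, are a basis of $\Gamma$ compatible with $v$. Since $f_1,\ldots,f_s$ is a regular sequence, the \emph{standard monomials}
\[
g^\beta f^\alpha\qquad(\beta\in\mathcal B,\ \alpha\in\N^s)
\]
are a basis of $R$. For rational $t>0$, give $g^\beta f^\alpha$ the weight $\sum\beta_kv_k+t|\alpha|$. Let $u_{g,t}(h)$ be the least weight of a standard monomial occurring in $h$, with $u_{g,t}(0)=\infty$. Write $\partial_i=\partial/\partial x_i$.

\begin{definition}\label{admissible}
The pair $(g,t)$ is \emph{admissible} if
\[
u_{g,t}(P_l(g))\geq w_l\quad\mbox{for all $l$},\qquad
u_{g,t}(\partial_ig_k)\geq v_k-t\quad\mbox{for all $i,k$}.
\]
\end{definition}

Since $P_l(G)=0$, the standard monomials with $\alpha=0$ which occur in $P_l(g)$ have weight greater than $w_l$. It follows that for any lift $g$, the pair $(g,t)$ is admissible when $t$ is large.

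\begin{lemma}\label{ringB}
Let $(g,t)$ be admissible and put $u=u_{g,t}$.
\begin{enumerate}
\item The filtration defined by $u$ is multiplicative. Its associated graded ring $B$ is free over $\C[f_1,\ldots,f_s]$, where $f_j$ also denotes its own class in weight $t$, and $B/(f_1,\ldots,f_s)=\Gamma_0$.
\item $B$ is a finitely generated normal Gorenstein domain, and its weight zero part is $\Gamma_Z$.
\item $u(\partial_ih)\geq u(h)-t$ for all $h\in R$ and all $i$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $\mathcal F^\lambda$ be the span of \emph{all} monomials $g^\beta f^\alpha$, $\beta\in\N^M$, of weight at least $\lambda$. This filtration is multiplicative, and $\gr_{\mathcal F}R$ is generated by the classes of the $g_k$ and $f_j$. By the first condition of Definition \ref{admissible} and the remark following it, the class of $P_l(g)$ in weight $w_l$ lies in the ideal $(f)$. So $\gr_{\mathcal F}R/(f)$ is a quotient of $\Gamma_0$.

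By induction on the degree, the classes of the standard monomials span $\gr_{\mathcal F}R$. In degree $k$ there are exactly $\dim R_k$ of them, so they are a basis. Thus $\mathcal F$ is the filtration defined by $u$, and (1) follows.

A local ring is normal, or Gorenstein, if its quotient by a regular sequence is. This applies at the vertex of $\Spec B$. The two properties then hold everywhere, because $B$ is positively graded by degree. The weight zero part of $B$ is that of $\Gamma_0$, since $t>0$. This proves (2).

Finally, $\partial_i$ lowers the weight of $g_k$ by at most $t$, by admissibility. It lowers the weight of $f_j$ by at most $t$, because $u\geq0$. The Leibniz rule gives (3). $\hfill\Box$

\begin{lemma}\label{minimal}
Among all admissible pairs $(g,t)$ there is one for which $t$ is least.
\end{lemma}

{\it Proof.} Choose $k$ with $v_k>0$. Some partial derivative of $g_k$, of order at most $\deg G_k$, is a nonzero constant. By Lemma \ref{ringB}(3), every admissible pair therefore has $t\geq v_k/\deg G_k$.

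For a fixed lift, admissibility amounts to finitely many inequalities $t\geq b/c$. Here $b$ is an integer, and $c$ is a positive integer of the form $|\alpha|$ or $|\alpha|+1$. So $c$ is bounded in terms of the degrees of the $P_l$ and $G_k$ alone. The least admissible $t$ for each lift thus lies in one fixed discrete set of positive rational numbers with bounded denominators. $\hfill\Box$

From now on $(g,t)$ is such a pair, and $B$ is its graded ring.

\subsection{The derivations $D_i$}\label{derivations}
By Lemma \ref{ringB}(3), $\partial_i$ induces a derivation $D_i$ of $B$, possibly zero, of degree $-a_i$ and weight $-t$. The $D_i$ commute, and they are locally nilpotent because they lower the degree. They define an action of a vector group $U$ on $\Spec B$, normalized by $T$.

The $D_i$ kill $\Gamma_Z$, since $B$ has no negative weights. The element
\[
h_{ij}:=D_if_j\in\Gamma_Z
\]
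is the restriction of $\partial_if_j$ to the cone over $Z$. By quasi-smoothness,
\begin{equation}\label{rank}
\mbox{$(h_{ij})$ has rank $s$ at every nonzero point of $\Spec\Gamma_Z$.}
\end{equation}

We use the standard description of the generic orbit of a unipotent group (see \cite{PV}). The field $L=(\Frac B)^U$ is the fraction field of $B^U$. By Rosenlicht's theorem, $U$ has a dense orbit on the geometric generic fiber over $L$. Orbits of unipotent groups on affine varieties are closed, so this orbit is the whole fiber. Thus $\Spec(B\otimes_{B^U}L)$ is an affine space over $L$, on which $U$ acts transitively by translations.

The $f_j$ are affine-linear functions on this space, and by (\ref{rank}) their linear parts are independent. Completing them to a system of affine coordinates, we get
\begin{equation}\label{coordinates}
B\subset B\otimes_{B^U}L=L[f_1,\ldots,f_s,y_1,\ldots,y_p]
\end{equation}
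for some $p\geq0$. The $D_i$ span over $L$ all the derivations of this polynomial ring with constant coefficients. Setting $f=0$ in (\ref{coordinates}) shows that $L[y_1,\ldots,y_p]$ is a localization of $\Gamma_0$.

Let $\omega$ be a homogeneous generator of the canonical module of $B$. The units of $B$ are constants and $U$ has no nontrivial characters, so $\omega$ is $U$-invariant. Its residue along $f=0$ generates the canonical module of $\Gamma_0$. After scaling, there is therefore a top form $\omega_L$ of $L$ such that
\begin{equation}\label{forms}
\omega_0=\omega_L\wedge dy_1\wedge\cdots\wedge dy_p,\qquad
\omega=\omega_0\wedge df_1\wedge\cdots\wedge df_s .
\end{equation}

\section{Four estimates}\label{estimates}

\subsection{Multiplying and differentiating}

\begin{lemma}\label{multiply}
Let $E$ be a $T$-invariant prime divisor on $\Spec B$, and let $x\in B$ be a nonzero homogeneous element of degree $a>0$ which vanishes on $E$. Then
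\[
\liminf_{z\to1}\mean{\ord_E}_z\geq 1/a .
\]
\end{lemma}

{\it Proof.} Let $H(z)$ be the Hilbert series of $B$. The ideal $\{\ord_E\geq r\}$ contains $x^rB$, so its Hilbert series is at least $z^{ar}H(z)$. Summing over $r\geq1$ gives $\mean{\ord_E}_z\geq(1-z)z^a/(1-z^a)$. $\hfill\Box$

\begin{lemma}\label{differentiate}
Suppose $B$ is a subring of a polynomial ring $K[\xi_1,\ldots,\xi_q]$ over a field $K\supset\C$. Suppose that for each $k$, some nonzero $K$-multiple of $\partial/\partial\xi_k$ restricts to a homogeneous derivation of $B$ of degree $-b_k<0$. Let $\deg_\xi$ be the total degree in the $\xi_k$. Then
\[
\liminf_{z\to1}\mean{-\deg_\xi}_z\geq-\sum_{k=1}^q\frac1{b_k}.
\]
\end{lemma}

{\it Proof.} Order $\N^q$ by total degree and then lexicographically. Filter each graded piece of $B$ by the largest exponent of $\xi$ which occurs. Let $H_\lambda(z)$ be the Hilbert series of the quotient belonging to $\lambda\in\N^q$, so that $\sum_\lambda H_\lambda=H$.

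If $\lambda_k\geq1$, then the $k$th derivation maps the quotient belonging to $\lambda$ injectively to the one belonging to $\lambda-\mathbf e_k$, where $\mathbf e_k$ is the $k$th unit vector. Hence $H_\lambda\leq z^{b_k}H_{\lambda-\mathbf e_k}$, and
\[
\sum_\lambda\lambda_kH_\lambda=\sum_{r\geq1}\ \sum_{\lambda_k\geq r}H_\lambda\leq\sum_{r\geq1}z^{b_kr}H=\frac{z^{b_k}}{1-z^{b_k}}H .
\]
Since $\mean{-\deg_\xi}_z=-(1-z)\sum_\lambda|\lambda|H_\lambda/H$, the lemma follows. $\hfill\Box$

Write $\deg_U$ for the total degree in the polynomial ring (\ref{coordinates}). Choose $s+p$ of the $D_i$ which are independent over $L$, and take affine coordinates dual to them. Each $D_i$ lowers the degree by at least $a_0$, so Lemma \ref{differentiate} gives
\begin{equation}\label{Ubound}
\liminf_{z\to1}\mean{-\deg_U}_z\geq-\frac{s+p}{a_0}.
\end{equation}

\subsection{Passing from $B$ to $\Gamma_0$}
Order $\N^s$ by total degree and then lexicographically. Expand a nonzero homogeneous $b\in B$ in standard monomials. Let $\alpha(b)$ be the \emph{least} exponent of $f$ which occurs, and let $\bar b\in\Gamma_0$ be the class of the coefficient of $f^{\alpha(b)}$. Then $\bar b$ is also the coefficient of $f^{\alpha(b)}$ when $b$ is regarded, through (\ref{coordinates}), as a polynomial in $f$ over $L[y_1,\ldots,y_p]$.

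\begin{lemma}\label{restrict}
Let $w$ be a weight function on $B$, and let $\nu$ be a weight function on $\Gamma_0$ for which $\mean{\nu}$ exists. Suppose that, for some constant $c$,
\[
\nu(\bar b)\geq w(b)+c\,|\alpha(b)|
\]
for all nonzero homogeneous $b$. Then
\[
\mean{\nu}\geq\liminf_{z\to1}\mean{w}_z+c\sum_{j=1}^s\frac1{d_j}.
\]
\end{lemma}

{\it Proof.} Choose a basis of $B_k$ compatible with both $w$ and the filtration by $\alpha(b)$. As $b$ runs over the basis vectors with $\alpha(b)=\alpha$, the elements $\bar b$ run over a basis of $(\Gamma_0)_{k-\alpha\cdot d}$. Therefore
\[
\sum_\alpha W_{k-\alpha\cdot d}(\nu)\geq W_k(w)+c\sum_\alpha|\alpha|\dim(\Gamma_0)_{k-\alpha\cdot d}.
\]
Multiply by $z^k$ and sum. The Hilbert series of $B$ is that of $\Gamma_0$ divided by $\prod(1-z^{d_j})$, so we obtain
\[
\mean{\nu}_z\geq\mean{w}_z+c\,(1-z)\sum_j\frac{z^{d_j}}{1-z^{d_j}}.
\]
Now let $z\to1$. $\hfill\Box$

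\subsection{Poles and log discrepancies}
For a derivation $\theta$ of a field with a valuation $\mu$, put
\[
\|\theta\|_\mu=\sup_{b\neq0}\bigl(\mu(b)-\mu(\theta b)\bigr).
\]

\begin{lemma}\label{poles}
Let $K'$ be a function field, and let $K=K'(\xi_1,\ldots,\xi_q)$ be purely transcendental over it. Let $\mu$ be an integer-valued divisorial valuation of $K$ with all $\mu(\xi_k)\geq0$, whose restriction $\mu'$ to $K'$ is nontrivial. Let $\omega'$ be a nonzero top form of $K'$, and put
\[
\omega''=\omega'\wedge d\xi_1\wedge\cdots\wedge d\xi_q,\qquad
e=\max\{0,\|\partial/\partial\xi_1\|_\mu,\ldots,\|\partial/\partial\xi_q\|_\mu\}.
\]
\begin{enumerate}
\item The numbers $e$ and $A_{\omega'}(\mu')$ are integers, and $A_{\omega'}(\mu')\leq A_{\omega''}(\mu)-e$.
\item Every coefficient $b_\alpha$ of a polynomial $b\in K'[\xi]$ satisfies $\mu'(b_\alpha)\geq\mu(b)-e\deg_\xi b$.
\end{enumerate}
\end{lemma}

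{\it Proof.} A nontrivial restriction of a divisorial valuation is divisorial. Let $\zeta_1$ be a uniformizer for $\mu'$, and let $\zeta_2,\ldots,\zeta_r$ be units which lift a transcendence basis of its residue field. Write
\[
\omega'=G\,d\log\zeta_1\wedge\cdots\wedge d\log\zeta_r .
\]
Then $A_{\omega'}(\mu')=\mu(G)$, which is an integer.

Let $\Lambda$ be the module of logarithmic $1$-forms at the generic point of the divisor defining $\mu$. It is free over the valuation ring, and it contains $d\log b$ for every $b\in K^*$. The forms $d\log\zeta_i$ and $d\xi_k=\xi_k\,d\log\xi_k$ lie in $\Lambda$, and they are a $K$-basis of $\Omega_K$. Let $\rho\geq0$ be the value under $\mu$ of their determinant with respect to a basis of $\Lambda$. Then
\[
A_{\omega''}(\mu)=\mu(G)+\rho .
\]
By Cramer's rule, the coordinates of $d\log b$ in our $K$-basis have value at least $-\rho$. The coefficient of $d\xi_k$ is $b^{-1}\partial b/\partial\xi_k$. So $e\leq\rho$, which proves (1).

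Statement (2) follows from Taylor's formula
\[
b_\alpha=\sum_{\lambda}\frac{(-\xi)^\lambda}{\alpha!\,\lambda!}\Bigl(\frac{\partial}{\partial\xi}\Bigr)^{\alpha+\lambda}b,
\]
in which only terms with $|\alpha+\lambda|\leq\deg_\xi b$ occur. $\hfill\Box$

\section{Two test valuations}\label{tests}

\subsection{The orbits have dimension $s$}

\begin{lemma}\label{pzero}
In (\ref{coordinates}) we have $p=0$.
\end{lemma}

{\it Proof.} Suppose $p\geq1$. On $\Frac\Gamma_0=L(y_1,\ldots,y_p)$ let $\nu=-\deg_y$ be the order along the hyperplane at infinity. It is $T$-invariant, because $T$ normalizes $U$ and preserves the ideal $(f)$. It is trivial on $L$, which contains $\Gamma_Z$. By (\ref{forms}), $A(\nu)=-p$.

For homogeneous $b\in B$ we have $\deg_Ub\geq|\alpha(b)|+\deg_y\bar b$. So Lemma \ref{restrict} applies with $w=-\deg_U$ and $c=1$. Together with (\ref{Ubound}) it gives
\[
\mean{\nu}\geq-\frac{s+p}{a_0}+\sum_j\frac1{d_j}>-\frac{s+p}{a_0}.
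\]
Since $s+p\leq2sp$, it follows from (\ref{gammabound}) that $\gamma\mean{\nu}>-p=A(\nu)$. This contradicts Lemma \ref{test}. $\hfill\Box$

Thus $B\subset L[f_1,\ldots,f_s]$. Setting $f=0$ identifies $L$ with $\Frac\Gamma_0$, compatibly with $T$, and identifies $\omega_L$ with $\omega_0$. Let $\theta_j=\partial/\partial f_j$. It is a rational vector field on $\Spec B$, of degree $-d_j$ and weight $-t$, and
\begin{equation}\label{Dtheta}
D_i=\sum_jh_{ij}\theta_j .
\end{equation}

\subsection{The vector fields have no poles}
Hypothesis (B) enters only in the next lemma. We treat a weaker hypothesis at the same time:
\begin{itemize}
\item[(B$'$)] At every point of $X$, some coordinate $x_i$ with $2a_i\leq d_1$ is nonzero.
\end{itemize}

\begin{lemma}\label{regular}
Suppose that (B) holds, or that (B$'$) holds and $\delta<1$. Then $\theta_jB\subset B$ for all $j$.
\end{lemma}

{\it Idea of proof.} A polar divisor gives a valuation with $A\leq0$. If $A<0$, the crude bound (\ref{Ubound}) is enough. If $A=0$, we must show that the mean weight is positive. But in that case all poles are simple, so a single coordinate clears them and gives a better derivation.

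{\it Proof.} Let $\mathcal E$ be the finite set of prime divisors on $\Spec B$ along which all elements of $\Gamma_Z$ of positive degree vanish. These divisors are $T$-invariant. By (\ref{Dtheta}) and Cramer's rule, the product of $\theta_j$ with any $s\times s$ minor of $(h_{ik})$ preserves $B$. So by (\ref{rank}), $\theta_j$ is regular along every prime divisor not in $\mathcal E$.

If $\|\theta_j\|_{\ord_E}\leq0$ for all $j$ and all $E\in\mathcal E$, we are done, since $B$ is normal. Otherwise, choose $E\in\mathcal E$ and $j$ so that
\[
e=\|\theta_j\|_{\ord_E}\geq1
\]
is as large as possible. Applying (B) or (B$'$) at a point of $Z$, choose a coordinate $x$ which is nonzero in $\Gamma_Z$ and whose degree $a$ satisfies $2a<d_1$ or $2a\leq d_1$, respectively. It vanishes along every divisor in $\mathcal E$.

Let $\nu$ be the restriction of $\ord_E$ to $L=\Frac\Gamma_0$. It is $T$-invariant, and it is positive on all elements of $\Gamma_Z$ of positive degree. Since $A_\omega(\ord_E)=1$, Lemma \ref{poles}(1) shows that $A(\nu)$ is an integer and that
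\[
A(\nu)\leq1-e .
\]
For $b=\sum b_\alpha f^\alpha\in B$, with $b_\alpha\in L$, put $\eta(b)=\min_\alpha\nu(b_\alpha)$. Then $\nu(\bar b)\geq\eta(b)$, so Lemma \ref{restrict} with $c=0$ gives
\begin{equation}\label{nueta}
\mean{\nu}\geq\liminf_{z\to1}\mean{\eta}_z .
\end{equation}

{\it Case 1: $A(\nu)\leq-1$.} Then $A(\nu)\leq\min\{-1,1-e\}\leq-e/2$. By Lemma \ref{poles}(2), $\eta\geq\ord_E-e\deg_U$ on $B$. Combining (\ref{nueta}), (\ref{superadd}), Lemma \ref{multiply} and (\ref{Ubound}), we get
\[
\mean{\nu}\geq\frac1a-\frac{es}{a_0}.
\]
By (\ref{gammabound}), $\gamma\mean{\nu}>-e/2\geq A(\nu)$. This contradicts Lemma \ref{test}.

{\it Case 2: $A(\nu)=0$.} Then $e=1$. Put $L'=L(f_k:k\neq j)$, and let $\nu'$ be the restriction of $\ord_E$ to $L'$. Let
\[
\omega'=\omega_0\wedge\bigwedge_{k\neq j}df_k,\qquad
e'=\max\{0,\ \|\theta_k\|_{\nu'}:k\neq j\}.
\]
Apply Lemma \ref{poles}(1) to the two extensions $L\subset L'\subset L'(f_j)$:
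\[
0=A(\nu)\leq A_{\omega'}(\nu')-e'\leq(1-e)-e'=-e' .
\]
So $e'=0$. (If $s=1$ this is trivially true.) Now apply Lemma \ref{poles}(2), first to the variable $f_j$ over $L'$ and then to the remaining variables over $L$. The second step loses nothing, so
\begin{equation}\label{onevariable}
\eta(b)\geq\ord_E(b)-\deg_{f_j}b\qquad\mbox{for all nonzero }b\in B .
\end{equation}

By the maximality of $e$, the vector field $\theta_j$ has at most a simple pole along each divisor in $\mathcal E$. Since $B$ is normal, $x\theta_j$ preserves $B$. It has degree $-(d_j-a)<0$, and $x\in L'$. Lemma \ref{differentiate}, applied to $B\subset L'[f_j]$, gives
\[
\liminf_{z\to1}\mean{-\deg_{f_j}}_z\geq-\frac1{d_j-a}.
\]
Combining this with (\ref{nueta}), (\ref{onevariable}), (\ref{superadd}) and Lemma \ref{multiply}, we get
\[
\mean{\nu}\geq\frac1a-\frac1{d_j-a}.
\]
Under (B) the right side is positive, so $\gamma\mean{\nu}>0=A(\nu)$, contrary to Lemma \ref{test}. Under (B$'$) it is nonnegative, and when $\delta<1$ this contradicts the strict form of Lemma \ref{test}. $\hfill\Box$

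\section{K-stability of weighted complete intersections}\label{together}

\subsection{The stability theorem}

\begin{theorem}\label{main}
Let $X\subset\Pro(a_0,\ldots,a_N)$ be a quasi-smooth Fano complete intersection of dimension $n\geq1$, codimension $s$ and index $I$. Let $a_0$ be the least weight and $d_1$ the least degree of an equation. Suppose that
\[
2sI\leq(n+1)a_0 .
\]
\begin{enumerate}
\item If at every point of $X$ some coordinate $x_i$ with $2a_i<d_1$ is nonzero, then $X$ is K-stable.
\item If at every point of $X$ some coordinate $x_i$ with $2a_i\leq d_1$ is nonzero, then $X$ is K-semistable.
\end{enumerate}
\end{theorem}

{\it Proof.} Suppose not. Then $\delta\leq1$ in case (1), and $\delta<1$ in case (2). Let $(g,t)$ be an admissible pair with $t$ least, and let $u$ and $B$ be as in Lemma \ref{ringB}. By Lemmas \ref{pzero} and \ref{regular}, $B\subset L[f_1,\ldots,f_s]$ and every $\theta_j$ preserves $B$. So the constant term map
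\[
\pi(b)=\sum_\lambda\frac{(-f)^\lambda}{\lambda!}\,\theta^\lambda b
\]
is a ring homomorphism from $B$ to $B\cap L$. It preserves degree and weight, it kills the $f_j$, and $\pi(b)\equiv b$ modulo $(f)$.

Let $[g_k]\in B$ be the class of $g_k$. Choose a homogeneous $g'_k\in R$ whose class in $B$ is $\pi[g_k]$. Since $\pi[g_k]$ maps to $G_k$ in $\Gamma_0$, the tuple $g'$ is a lift. The classes of its standard monomials are a basis of $B$, so $u_{g',t}=u$.

The element $P_l([g])$ lies in $(f)$, so $P_l(\pi[g])=\pi P_l([g])=0$. Also $D_i\pi[g_k]=0$, because $\pi[g_k]\in L$. In terms of $R$, these two facts say that
\[
u_{g',t}(P_l(g'))>w_l,\qquad u_{g',t}(\partial_ig'_k)>v_k-t
\]
for all $l,i,k$. These are finitely many strict inequalities between continuous functions of $t$. They remain true if $t$ is decreased slightly. This contradicts the minimality of $t$. $\hfill\Box$

\subsection{Applications}

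\begin{corollary}\label{indexone}
Let $X$ be a quasi-smooth Fano weighted complete intersection whose equations contain no linear or quadratic monomials. If $2sI\leq(n+1)a_0$, then $X$ is K-stable. This inequality holds whenever $I\leq a_0$. In particular, every such $X$ of index one is K-stable.
\end{corollary}

{\it Proof.} Each monomial of $\partial_if_1$ is a product of at least two variables and has degree less than $d_1$. So it involves a variable of degree less than $d_1/2$. If all such variables vanished at a point of $X$, then $df_1$ would vanish there, contrary to quasi-smoothness. Thus (B) holds.

It remains to see that $2s\leq n+1$. The cone $\Spec\Gamma$ is a klt complete intersection. By inversion of adjunction for complete intersections \cite{EM}, the pair consisting of $\mathbb A^{N+1}$ and the ideal $(f_1,\ldots,f_s)$ with coefficient $s$ is log canonical. The ideal has order at least $3$ at the origin. Blowing up the origin gives $3s\leq N+1=n+1+s$. $\hfill\Box$

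For example, every quasi-smooth fourfold $X_{12,12}\subset\Pro(3,3,3,4,4,4,4)$ is K-stable. In ordinary projective space, every smooth Fano complete intersection with $2sI\leq n+1$ is K-semistable, and it is K-stable if no equation is a quadric.

In codimension one, quadratic terms cause no trouble.

\begin{corollary}\label{hypersurface}
A quasi-smooth Fano weighted hypersurface of dimension $n\geq2$ with $2I\leq(n+1)a_0$ is K-stable.
\end{corollary}

{\it Proof.} If $a_i+a_k\geq d_1$ for some $i\neq k$, then $I\geq na_0>(n+1)a_0/2$. So this does not happen. In particular, at most one variable $x_k$ has $2a_k\geq d_1$, and (B) could fail only at its coordinate point. If this point lay on $X$, quasi-smoothness would require a monomial $x_ix_k^r$ in $f_1$, with $i\neq k$ and $r\geq1$. By degree $r=1$, so $a_i+a_k=d_1$, which we have excluded. $\hfill\Box$

Finally, by the theorem of Collins and Sz\'ekelyhidi \cite{CS}, a K-stable Fano cone with an isolated singularity has a Ricci-flat K\"ahler cone metric. So in the situation of Theorem \ref{main}(1), the link of $\{f_1=\cdots=f_s=0\}$ carries a Sasaki--Einstein metric, and $X$ carries an orbifold K\"ahler--Einstein metric.

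\section{Additional remarks}

\subsection{What is left of the index one problem?}\label{remains}
For $n\geq2$, the varieties of index one not covered above have $s\geq2$ and have quadratic terms in their equations. For these, either hypothesis can fail.

Hypothesis (B) was used only at one point of the center $Z$. So if (A) holds and $X$ is not K-stable, the proof shows that $Z$ lies in the locus where all coordinates of degree less than $d_1/2$ vanish. I do not know how to exclude such centers.

For $n=1$ they really occur. The curve $xy+w^k=0$ satisfies (A) when $w$ has the least degree. If $\deg x\neq\deg y$, the action with weights $(1,-1,0)$ has nonzero Futaki invariant, so the curve is K-unstable.

\subsection{Is the factor $s$ necessary?}
Section \ref{example} shows that (A) is sharp for $s=1$, but I have no reason to think that it is sharp for $s\geq2$. The factor $s$ enters in Lemma \ref{pzero} and in Case 1 of Lemma \ref{regular}. In both places the average degree in a few directions is bounded by the average degree in all the directions of an orbit. A bound of the first kind which did not depend on $s$ would remove the codimension from the theorem.

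\end{document}
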